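\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
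\newcommand{\hg}{\widehat{g}}
\newcommand{\eps}{\varepsilon}

\title[Poincar\'e--Einstein metrics with prescribed boundary]{Poincar\'e--Einstein four-manifolds with prescribed conformal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every conformal class of nonnegative Yamabe type on the three-sphere is the conformal boundary of a complete Poincar\'e--Einstein metric on the four-ball. More generally, every closed connected orientable conformal three-manifold of nonnegative Yamabe type which contains no flat metric bounds a complete Poincar\'e--Einstein orbifold. This orbifold is a smooth handlebody if the fundamental group is torsion-free.

The proof rests on an a priori estimate: near infinity, a Poincar\'e--Einstein manifold is controlled by its conformal boundary alone, whatever its topology and whatever the sign of the Yamabe constant. It also follows that the volume-renormalized mass is bounded from below on the Poincar\'e--Einstein four-manifolds with a given conformal boundary.
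\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Poincar\'e--Einstein (PE) manifold is a complete conformally compact manifold $(M^{n+1},g)$ with $\ric_g=-ng$. Its metric induces a conformal class on the boundary $\Sigma^n$ of the compactification, and the basic problem of the subject is to decide which conformal classes arise in this way. There is always a solution near the boundary \cite{FG12,GS20}, and nondegenerate complete solutions can be perturbed \cite{GL91,Biq00,Lee06}. On the other hand, some conformal classes of positive Yamabe type on $S^7$ bound no PE metric on the ball \cite{GH17}.

The same problem underlies the volume-renormalized mass $\m_{\rm VR}$ of Dahl, Kr\"oncke and McCormick \cite{DKM}. The PE metrics are the critical points of this mass among metrics of constant scalar curvature, and they are also the critical points of the associated expander entropy. The local positive mass theorem of \cite{DKM} starts from such a critical point. It does not address whether one exists for a given conformal boundary.

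In this paper, we treat the existence problem for $n=3$ and conformal classes of nonnegative Yamabe type. Suppose that a closed connected orientable three-manifold $\Sigma$ has such a class which contains no flat metric. Then $\Sigma$ admits a metric of positive scalar curvature, so by Perelman's work
\[
\Sigma\cong S^3/\Gamma_1\,\#\cdots\#\,S^3/\Gamma_k\,\#\,l\,(S^1\times S^2),\qquad k,l\geq0,
\]
with nontrivial finite groups $\Gamma_j$. Let $X_\Sigma$ be the corresponding boundary connected sum of the orbifolds $B^4/\Gamma_j$ and $l$ copies of $S^1\times B^3$. Our main result is the following.

\begin{introthm}\label{A}
Let $(\Sigma,[\sigma])$ be a closed connected orientable conformal three-manifold of nonnegative Yamabe type, and assume that $[\sigma]$ contains no flat metric. Then the interior of $X_\Sigma$ carries a complete PE metric whose conformal boundary is isometric to $(\Sigma,[\sigma])$.

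In particular, every conformal class of nonnegative Yamabe type on $S^3$ bounds a smooth PE metric on the ball, and every such class on a connected sum of copies of $S^1\times S^2$ bounds a smooth PE metric on a handlebody.
\end{introthm}

For $k>0$, the metric is the quotient of a smooth PE metric by a finite group. We do not decide whether a smooth filling exists in that case, and we make no claim of uniqueness.

The main obstacle in a continuity argument is that curvature might concentrate closer and closer to the conformal boundary. We show that this never happens. A metric $\sigma$ in the conformal class determines a geodesic defining function $x$, which extends naturally to all of $M$, see \eqref{eq:r}. Let $V(t)$ be the volume of a ball of radius $t$ in $\Hy^{n+1}$.

\begin{introthm}\label{B}
Let $\K$ be a compact set of metrics on a closed manifold $\Sigma^n$, $n\geq3$, and let $\eta>0$. There is an $a>0$ with the following property. If $(M,g)$ is any PE manifold with conformal boundary $(\Sigma,[\sigma])$, $\sigma\in\K$, then
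\[
\vol B(p,t)\geq(1-\eta)V(t)\qquad\text{for all }t>0\text{ and all }p\text{ with }x(p)\leq a.
\]
\end{introthm}

In dimension four, we improve this to a weighted estimate. Let $W$ be the Weyl tensor, and let $g_\sigma$ be the model metric \eqref{eq:model}, which depends only on $\sigma$.

\begin{introthm}\label{C}
Let $\K$ be a compact set of metrics on a closed three-manifold $\Sigma$ and let $2<\delta<3$. There are positive constants $a,C_0,C_1,\dots$ such that the following holds for every PE manifold $(M,g)$ with conformal boundary $(\Sigma,[\sigma])$, $\sigma\in\K$. The set $\{x<a\}$ is an embedded geodesic collar on which $|W|\leq C_0x^\delta$, and there is a chart $\Psi:(0,a)\times\Sigma\to M$ with
\[
|\nabla^j(\Psi^*g-g_\sigma)|\leq C_jx^\delta\qquad\text{for all }j\geq0.
\]
\end{introthm}

Neither theorem involves the topology of $M$ or the sign of the Yamabe constant. These enter only when we control the interior.

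\begin{introthm}\label{D}
Let $\sigma_i\to\sigma$ be metrics on a closed connected three-manifold, where $[\sigma]$ has nonnegative Yamabe type and contains no flat metric. Let $(M_i,g_i)$ be PE manifolds with conformal boundaries $[\sigma_i]$. Then the integrals $\int_{M_i}|W|^2$ and the Euler characteristics $\chi(M_i)$ are bounded. If every $M_i$ embeds smoothly in a homology four-sphere, then a subsequence converges, in the sense of Definition \ref{def:conv}, to a PE manifold with conformal boundary $[\sigma]$.
\end{introthm}

The conclusion fails for flat tori \cite{And06}; see \cite{LL26} for further degenerations to cusps.

Our last result concerns the mass. For three-manifolds asymptotic to hyperbolic space, its positivity was proved in \cite{McC26}, after special cases in \cite{DKM}. For critical points in dimension four, we obtain a lower bound for every conformal boundary.

\begin{introthm}\label{E}
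Let $\hg$ be a PE metric whose conformal boundary is a closed connected three-manifold $(\Sigma,[\sigma])$. Then $\m_{{\rm VR},\hg}$ is bounded from below on the set of all PE manifolds with this conformal boundary. If $[\sigma]$ has nonnegative Yamabe type and contains no flat metric, then $\m_{{\rm VR},\hg}$ is also bounded from above, and it takes only finitely many values on those PE manifolds which embed in a homology four-sphere.
\end{introthm}

Let us compare these results with earlier work. Anderson \cite{And08} stated a properness theorem for the boundary map over classes of nonnegative scalar curvature, under a homological condition on $M$. From it he deduced, by a degree argument, existence on the ball for the component of the round metric, which by Marques \cite{Mar12} contains all positive classes. The statement of Theorem \ref{A} for the sphere, the kind of compactness in Theorem \ref{D}, and the overall strategy therefore go back to him. Later work has nevertheless treated both the compactness and the existence on the ball as open problems, see \cite{CG22,CG25}. The compactness theorems of Chang, Ge and Qing \cite{CG18,CGQ20,CG25} require further hypotheses on the fillings or on their boundaries, and the rigidity theorem of Lee and Wang \cite{LW25} for boundary blow-up limits assumes curvature decay. We use no result from \cite{And08}. To our knowledge, Theorems \ref{B} and \ref{C}, and Theorem \ref{A} for general $\Sigma$, have not been stated before.

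The starting point for Theorem \ref{B} is the inequality of Dutta and Javaheri \cite{DJ10} and Li, Qing and Shi \cite{LQS17}, which bounds volume ratios in $M$ from below by the Yamabe constant of the boundary. Our main observation is that this inequality can be localized. Each point $p\in M$ defines a subsolution of the Yamabe equation on $\Sigma$, and its maximum tends to infinity as $x(p)\to0$. The subsolution must then concentrate, and as in the Yamabe problem, concentration sees the Sobolev constant of the round sphere instead of that of $\Sigma$. Two later steps adapt known ideas. Bubbles are excluded by topology, as in \cite{And08,CGQ20}, and we replace degree theory by the analytic continuation method of Dancer \cite{Dan73,BT03}.

The paper is organized as follows. Section \ref{sec:not} fixes notation. Theorem \ref{B} is proved in Section \ref{sec:vol}, Theorem \ref{C} in Section \ref{sec:collar}, and Theorem \ref{D} in Section \ref{sec:cpt}. In Section \ref{sec:ex} we describe the moduli space locally and prove Theorem \ref{A}. Theorem \ref{E} is proved in Section \ref{sec:mass}.

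\section{Notation and definitions}\label{sec:not}

The manifold $\Sigma$ has dimension $n\geq3$, and $n=3$ from Section \ref{sec:collar} on. Metrics on $\Sigma$ are smooth, and sets of metrics carry the $C^\infty$-topology. We write $P$ for the Schouten endomorphism of $\sigma$, so that $2(n-1)\tr P=\scal_\sigma$. Our Laplacian is $\Delta=-\tr\nabla^2$, the conformal Laplacian is $L_\sigma=\frac{4(n-1)}{n-2}\Delta+\scal_\sigma$, and $\omega_n$ is the volume of the unit $n$-sphere.

PE manifolds are connected and conformally compact of class $C^2$, with smooth conformal boundary. We use the following regularity theorem \cite[Theorem A]{CDLS05}, together with the Fefferman--Graham expansion \cite{FG12}. For every metric $\sigma$ in the conformal class there is an embedding $\Phi:(0,a)\times\Sigma\to M$, which extends to a $C^1$ collar of the compactification by the identity of $\Sigma$, such that
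\begin{equation}\label{eq:FG}
\Phi^*g=x^{-2}(dx^2+\sigma_x),\qquad \sigma_x=\sigma-x^2\sigma(P\cdot,\cdot)+O(x^3).
\end{equation}
The family $\sigma_x$ is $C^3$ up to $x=0$, and it is smooth up to $x=0$ if $n=3$.

\begin{defn}
A \emph{filling} of $\sigma$ is a PE manifold together with its \emph{normal collar} $\Phi$. An \emph{isomorphism} of fillings is an isometry $f$ with $f\circ\Phi=\Phi'$ for small $x$.
\end{defn}

Let $\Sigma_R=\Phi(\{e^{-R}\}\times\Sigma)$. We extend $r=-\log x$ to a $1$-Lipschitz function on $M$ by
\begin{equation}\label{eq:r}
r(p)=\lim_{R\to\infty}\big(R-d(p,\Sigma_R)\big),\qquad x(p)=e^{-r(p)}.
\end{equation}
Replacing $\sigma$ by $e^{2w}\sigma$ changes $r$ by at most $\sup|w|$.

\begin{lem}\label{lem:iso}
An isometry $f$ between two fillings of $\sigma$ is an isomorphism if $d(f\circ\Phi,\Phi')\to0$ uniformly as $x\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:r} we have $r'\circ f=r$. Hence $f$ maps the gradient line $\Phi(\cdot,\xi)$ to a gradient line $\Phi'(\cdot,\xi')$. If $\xi'\neq\xi$, then $\Phi'(x,\xi)$ and $\Phi'(x,\xi')$ diverge from each other as $x\to0$, contrary to the assumption.
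\end{proof}

Now let $n=3$. For small $x$ we define the model metric
\begin{equation}\label{eq:model}
g_\sigma=x^{-2}\Big(dx^2+\sigma\big((1-\tfrac12x^2P)\,\cdot\,,(1-\tfrac12x^2P)\,\cdot\,\big)\Big).
\end{equation}
We use the weighted H\"older spaces $C^{j,\alpha}_\mu=x^\mu C^{j,\alpha}$ of \cite{Lee06}, and $C^\infty_\mu$ is their intersection over all $j$. The radial curvatures of $g_\sigma$ equal $-1$. Since the curvature of a three-manifold is determined by $P$, the Gauss and Codazzi equations show that the curvature tensor of $g_\sigma$ differs from that of constant curvature $-1$ by an element of $C^\infty_3$. By \eqref{eq:FG}, every filling satisfies $\Phi^*g-g_\sigma\in C^\infty_3$. In particular, $|W|=O(x^3)$, with a constant which a priori depends on $g$.

We fix $\mu=9/4$ for the rest of the paper.

\begin{defn}
A \emph{chart} of a filling is an embedding $\Psi:(0,a)\times\Sigma\to M$ such that $\Psi^*g-g_\sigma\in C^\infty_\mu$ and $d(\Psi,\Phi)\to0$ as $x\to0$.
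\end{defn}

In Theorem \ref{C} we may assume that $\delta>\mu$, so that the map $\Psi$ there is a chart in this sense.

Conversely, suppose that $(M,g)$ is complete with $\ric_g=-3g$, and that $\Psi$ is an embedding onto a neighborhood of infinity with $\Psi^*g-g_\sigma\in C^\infty_\mu$. Since $\mu>2$, the metric $x^2\Psi^*g$ is $C^2$ up to $x=0$, so $(M,g)$ is a filling of $\sigma$. Along $\Sigma$, the differential of $\Psi^{-1}\circ\Phi$ is conformal for $dx^2+\sigma$ and fixes $T\Sigma$, so it is the identity. Therefore $\Psi$ is a chart of this filling.

\section{Volume comparison near the conformal boundary}\label{sec:vol}

For a point $p$ in a complete manifold with $\ric=-ng$, let
\[
\theta(p)=\lim_{t\to\infty}\frac{\vol B(p,t)}{V(t)}.
\]
By the Bishop--Gromov inequality, $\theta(p)V(t)\leq\vol B(p,t)\leq V(t)$ for all $t$. If $\theta(p)=1$, the manifold is $\Hy^{n+1}$.

\subsection{A subsolution of the Yamabe equation}

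The next proposition is a pointwise form of the inequality in \cite{DJ10,LQS17}.

\begin{prop}\label{prop:sub}
Let $(M,g)$ be a filling or a connected Riemannian covering of a filling, and let $(\Sigma,\sigma)$ be its boundary. For $p\in M$, the function $d(p,\cdot)-r$ extends continuously to $\Sigma$ with a Lipschitz boundary value $b_p$. The function $u_p=(2e^{-b_p})^{(n-2)/2}$ is a weak solution of
\begin{equation}\label{eq:sub}
L_\sigma u\leq n(n-1)\,u^{\frac{n+2}{n-2}},
\end{equation}
and
\begin{equation}\label{eq:mass}
\int_\Sigma u_p^{\frac{2n}{n-2}}\,dV_\sigma\leq\theta(p)\,\omega_n.
\end{equation}
If $\Sigma$ is compact, then $\max u_p=(2/x(p))^{(n-2)/2}$.
\end{prop}

\begin{proof}
In this proof, constants may depend on $g$ and $p$. Write $d_p=d(p,\cdot)$. Choose $R_0>r(p)$ so large that $\{r\geq R_0\}$ lies in the normal collar and $\nabla^2r\geq0$ there. Let $\gamma$ be a unit speed geodesic from $p$ to a point of $\{r>R_0\}$. After its last crossing of $\{r=R_0\}$, the function $r\circ\gamma$ is convex and increasing. Put $v=(1-\dot r^2)^{1/2}$. By \eqref{eq:FG} we have $\ddot r=(1+O(x^2))v^2$, so $\dot v=-(1+O(x^2))\dot r\,v$. Integration gives
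\begin{equation}\label{eq:angle}
v\leq Cx .
\end{equation}
Thus $|\nabla d_p-\nabla r|_g\leq Cx$ almost everywhere near infinity. This says that $d_p-r$ is Lipschitz with respect to $dx^2+\sigma$, so $b_p$ exists and is Lipschitz. If $\Sigma$ is compact, \eqref{eq:r} gives $\min b_p=-r(p)$, which is the last assertion.

Fix $\xi\in\Sigma$ and take minimizing geodesics from $p$ to $\Phi(x_j,\xi)$, with $x_j\to0$. By \eqref{eq:angle}, their $\Sigma$-coordinates at height $x$ lie within $Cx^2$ of $\xi$. Hence a subsequence converges to a ray $\gamma$ from $p$ which tends to $\xi$.

Let $\psi$ be a smooth function with $\psi\leq b_p$ near $\xi$ and $\psi(\xi)=b_p(\xi)$. Let $r_\psi$ be defined near $\xi$ in the same way as $r$, but for the metric $e^{-2\psi}\sigma$. Then $|\nabla r_\psi|=1$, and $r_\psi-r$ has boundary value $\psi$. Along the gradient lines of $r_\psi$, the function $d_p-r_\psi$ is nonincreasing and tends to $b_p-\psi\geq0$. Hence $d_p\geq r_\psi$ near $\xi$. Along $\gamma$, the function $d_p-r_\psi=t-r_\psi(\gamma(t))$ is nondecreasing and tends to zero. It therefore vanishes for large $t$.

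So $r_\psi$ touches $d_p$ from below at $\gamma(t)$, where $d_p$ is smooth. Laplace comparison gives
\[
\tr\nabla^2r_\psi\leq n\coth t=n+2ne^{-2t}+o(e^{-2t})\qquad\text{at }\gamma(t).
\]
By \eqref{eq:FG}, the left-hand side equals $n+e^{-2t}\tr P_\psi(\xi)+o(e^{-2t})$, where $P_\psi$ is the Schouten endomorphism of $e^{-2\psi}\sigma$. Thus $\tr P_\psi(\xi)\leq2n$. Equivalently, the scalar curvature of $4e^{-2\psi}\sigma$ at $\xi$ is at most $n(n-1)$.

We have shown that every smooth function which touches $u_p$ from above satisfies \eqref{eq:sub} at the point of contact. So $u_p$ is a viscosity subsolution of a linear equation $\Delta u=f$ with continuous $f$. Such a function is also a subsolution in the sense of distributions \cite{Ish95}.

Finally, let $K\subset\Sigma$ be compact and $\eps>0$. If $R$ is large, then $B(p,t)$ contains the set
\[
\{\Phi(e^{-s},\xi)\mid \xi\in K,\ R\leq s<t-b_p(\xi)-\eps\}.
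\]
The volume of this set is asymptotic to $\frac1n\int_Ke^{n(t-b_p-\eps)}dV_\sigma$ as $t\to\infty$, while $V(t)$ is asymptotic to $\frac1n2^{-n}\omega_ne^{nt}$. Letting $\eps\to0$ and exhausting $\Sigma$ gives \eqref{eq:mass}.
\end{proof}

\subsection{Concentration}

\begin{lem}\label{lem:sob}
Let $(\Omega,\sigma)$ be complete with $\scal_\sigma\geq0$, and assume that it is conformal to an open subset of $S^n$. If $u\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$ is a nonnegative weak solution of \eqref{eq:sub} and $u\not\equiv0$, then $\int_\Omega u^{2n/(n-2)}\geq\omega_n$.
\end{lem}

\begin{proof}
Put $q=\frac{2n}{n-2}$ and assume that $I=\int u^q$ is finite. For $\tau>0$, the set $\{u>\tau\}$ has finite measure, so $v=(u-\tau)_+$ lies in $L^2$. We test \eqref{eq:sub} with $\zeta^2v$, where $0\leq\zeta\leq1$ has compact support. Since $\scal_\sigma uv\geq\scal_\sigma v^2$, we get
\[
\int_\Omega\Big(\tfrac{4(n-1)}{n-2}|\nabla(\zeta v)|^2+\scal_\sigma(\zeta v)^2\Big)\leq n(n-1)I+\tfrac{4(n-1)}{n-2}\int_\Omega v^2|\nabla\zeta|^2 .
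\]
By conformal invariance and the sharp Sobolev inequality on $S^n$, the left-hand side is at least $n(n-1)\omega_n^{2/n}\|\zeta v\|_{L^q}^2$. By completeness, we can let $\zeta\to1$ with $\sup|\nabla\zeta|\to0$. We then let $\tau\to0$ and obtain $\omega_n^{2/n}I^{1-2/n}\leq I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If the theorem is false, there are fillings of metrics $\sigma_i\in\K$ and points $p_i$ with $x(p_i)\to0$ and $\theta(p_i)\leq1-\eta$. Let $u_{p_i}$ attain its maximum at $\xi_i$, and put
\[
\widetilde\sigma_i=(2/x(p_i))^2\sigma_i,\qquad v_i=u_{p_i}/\max u_{p_i}.
\]
By Proposition \ref{prop:sub}, $v_i$ satisfies \eqref{eq:sub} for $\widetilde\sigma_i$, and
\[
0<v_i\leq1=v_i(\xi_i),\qquad\int v_i^{\frac{2n}{n-2}}\,dV_{\widetilde\sigma_i}\leq(1-\eta)\omega_n .
\]
The pointed manifolds $(\Sigma,\widetilde\sigma_i,\xi_i)$ converge smoothly to $\R^n$, and $\Delta v_i\leq C$. By the Caccioppoli inequality, the $v_i$ are bounded in $H^1_{\rm loc}$. A subsequence therefore converges, weakly in $H^1_{\rm loc}$ and almost everywhere, to a solution $v$ of \eqref{eq:sub} on $\R^n$ with $0\leq v\leq1$.

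The mean value inequality gives $1\leq Cs^{-n}\int_{B(\xi_i,s)}v_i+Cs^2$ for $s\leq1$. Fixing a small $s$, we see that $v\not\equiv0$. By Fatou's lemma, $\int v^{2n/(n-2)}\leq(1-\eta)\omega_n$. This contradicts Lemma \ref{lem:sob}.
\end{proof}

\begin{cor}\label{cor:hyp}
Let $(M_i,g_i)$ be fillings of metrics in a compact set, and let $x(p_i)\to0$. Then $(M_i,g_i,p_i)$ converges smoothly to $\Hy^{n+1}$.
\end{cor}

\begin{proof}
Since $r$ is $1$-Lipschitz, Theorem \ref{B} shows that $\theta\to1$ uniformly on balls of fixed radius about $p_i$. By \cite[Section 3]{And90}, the harmonic radius is bounded from below wherever the Ricci curvature is bounded and all small balls have almost Euclidean volume. The Einstein equation then gives bounds on all derivatives. Every subsequential limit is a complete Einstein manifold with $\theta=1$.
\end{proof}

\section{A uniform collar in dimension four}\label{sec:collar}

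In this section we fix $\K$ and $\delta\in(\mu,3)$, and all constants depend only on these. We will also fix small constants $\lambda_0,\eps_0>0$. By Corollary \ref{cor:hyp}, we may assume that on $\{x\leq\lambda_0\}$ every filling has negative curvature, injectivity radius at least $10$, and uniform bounds on all derivatives of its curvature. The same holds for the metrics $g_\sigma$.

\subsection{Normal geodesics}

The curves $\Phi(\cdot,\xi)$ are geodesics with arclength parameter $-\log x$, so $\Phi$ extends to $(0,\infty)\times\Sigma$. Let $\ell$ be the largest number such that $\Phi$ is an embedding on $(0,\ell)\times\Sigma$. For $x\leq\ell$, the coordinate $x$ agrees with the function \eqref{eq:r}. By the usual description of the normal injectivity radius of a closed hypersurface, either there is a focal point at height $\ell$, or two normal geodesics meet at height $\ell$ with opposite velocities.

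In a parallel orthonormal frame along $\Phi(\cdot,\xi)$, write the restriction of $d\Phi$ to $T_\xi\Sigma$ as $x^{-1}\J$. Let $-1+\E$ be the Jacobi operator of the geodesic. Then $\E$ is a trace-free component of $W$. With primes denoting $x$-derivatives, the Jacobi equation and \eqref{eq:FG} give
\begin{equation}\label{eq:jac}
(x^{-1}\J')'=-x^{-3}\E\J,\qquad\J\to1,\quad x^{-1}\J'\to-P\quad\text{as }x\to0,
\end{equation}
for a suitable choice of the frame. We have $\sigma_x=\J^T\J$. The shape operator of the level sets of $r$ is $1+x^2U$, where $U=-x^{-1}\J'\J^{-1}$. From \eqref{eq:jac} we get $U'=xU^2+x^{-3}\E$, and hence
\begin{equation}\label{eq:ric}
(\tr U)'=x|U|^2\geq\tfrac13x(\tr U)^2,\qquad U(0)=P .
\end{equation}

Put $A(\lambda)=\sup_{x\leq\lambda}x^{-\delta}|W|$. Since $|W|=O(x^3)$, this supremum is attained and depends continuously on $\lambda$.

\begin{lem}\label{lem:ode}
Suppose that $\lambda\leq\min\{\ell,\lambda_0\}$ and that $A=A(\lambda)$ satisfies $A\lambda^\delta\leq\eps_0$. Then there are no focal points with $x\leq\lambda$, and on this set
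\[
|\Phi^*g-g_\sigma|\leq CAx^\delta,\qquad|U-P|\leq C(x^2+Ax^{\delta-2}).
\]
\end{lem}

\begin{proof}
Integrating \eqref{eq:jac} gives
\[
x^{-1}\J'=-P-\int_0^xs^{-3}\E\J\,ds .
\]
Since $\delta>2$, the integral is bounded by $CAx^{\delta-2}\sup|\J|$. A second integration gives $\sup|\J|\leq C+C\eps_0\sup|\J|$. So $\J$ is uniformly bounded if $\eps_0$ is small, and
\[
|x^{-1}\J'+P|\leq CAx^{\delta-2},\qquad|\J-(1-\tfrac12x^2P)|\leq CAx^\delta .
\]
For small $\lambda_0$ and $\eps_0$, the matrix $\J$ is close to the identity, and all assertions follow.
\end{proof}

This argument does not control tangential derivatives of $\sigma_x$. We therefore smooth the normal collar.

\begin{lem}\label{lem:smooth}
Under the assumptions of Lemma \ref{lem:ode}, there is a chart $\Psi$ on $(0,\lambda/100)\times\Sigma$ such that
\[
d(\Psi,\Phi)\leq C\eps,\qquad|\nabla^j(\Psi^*g-g_\sigma)|\leq C_j\eps,\qquad\text{where }\eps=Ax^\delta+x^3 .
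\]
\end{lem}

\begin{proof}
We identify the collar with its image under $\Phi$. The Weyl tensor of an Einstein metric satisfies an equation $\nabla^*\nabla W=\mathrm{Rm}*W$. Interior estimates thus give $|\nabla^jW|\leq C_jAx^\delta$ on $\{x\leq\lambda/10\}$. On this set, the curvature tensors of both $g$ and $g_\sigma$ differ from constant curvature $-1$ by $O(\eps)$, with all derivatives.

Fix a smooth function $\zeta\geq0$ which equals $1$ near $0$ and vanishes on $[1/4,\infty)$. Define $\Psi(p)$ as the center of mass \cite{Kar77}, with respect to $g$, of the measure $\zeta(d_{g_\sigma}(p,\cdot))\,dV_{g_\sigma}$.

To estimate $\Psi$ near a point $p$, let $B\subset\Hy^4$ be a ball of radius $2$ with center $o$. Map it to $M$ by normal coordinates $\phi_0$ and $\phi$ centered at $p$, for $g_\sigma$ and $g$ respectively. By the Jacobi equation, $\phi_0^*g_\sigma$ and $\phi^*g$ differ from the hyperbolic metric by at most $C_j\eps$ in $C^j$, where now $\eps=\eps(p)$.

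By Lemma \ref{lem:ode}, the map $f=\phi^{-1}\circ\phi_0$ fixes $o$ and changes hyperbolic distances in the unit ball by $O(\eps)$. In the hyperboloid model, a point is a linear function of the hyperbolic cosines of its distances to five points in general position. Hence $f$ is uniformly $O(\eps)$-close to an orthogonal map fixing $o$, and we choose $\phi$ so that this map is the identity.

For $z$ near $o$, the point $w=\phi^{-1}\Psi\phi_0(z)$ is determined by
\[
\int_B\zeta(d_0(z,z'))\,\exp_w^{-1}(f(z'))\,dV_0(z')=0 .
\]
Here $d_0$ and $dV_0$ refer to $\phi_0^*g_\sigma$, and $\exp$ refers to $\phi^*g$. Derivatives with respect to $z$ and $w$ do not fall on $f$. So the left-hand side is $C_j\eps$-close in $C^j$, as a function of $(z,w)$, to the same expression with both metrics hyperbolic and $f$ the identity. That expression has the nondegenerate zero $w=z$. By the implicit function theorem, $z\mapsto w$ is $C_j\eps$-close to the identity in $C^j$.

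This proves the estimates. Two points with the same image under $\Psi$ are $C\eps$-close, so they coincide by the $C^1$-estimate. Thus $\Psi$ is an embedding.
\end{proof}

\subsection{A linear Liouville theorem}

We realize $\Hy^4$ as $\{(x,y)\mid x>0,\ y\in\R^3\}$ with the metric $x^{-2}(dx^2+|dy|^2)$.

\begin{lem}\label{lem:liou}
Let $k$ be a symmetric two-tensor on $\Hy^4$ with $|\nabla^jk|\leq C_jx^\delta$ for all $j$. Let $\dot W$ be the derivative of the Weyl tensor in the direction $k$. If $\dive\dot W=0$, then $\dot W=0$.
\end{lem}

\begin{proof}
We use Euclidean components. The index $0$ stands for $x$, and $i,j,l$ are tangential indices. The tensor $\bar k=x^2k$ satisfies $|\partial^m\bar k|\leq C_mx^{\delta-m}$. By conformal invariance, $\dot W=x^{-2}w$, where $w$ is the linearized Weyl tensor of $\bar k$ at the flat metric. Put $T=x^{-1}w$, so that
\begin{equation}\label{eq:T}
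|T|\leq Cx^{\delta-3}.
\end{equation}
The conformal covariance of the divergence on Weyl tensors in dimension four turns $\dive\dot W=0$ into $\partial^aT_{abcd}=0$. In dimension four, this equation is equivalent to the second Bianchi identity for $T$. The two equations together show that every component of $T$ is harmonic.

The component $w_{0ijl}$ is a linear combination of components of the linearized curvature tensor with exactly one index $0$. Each of these is a linear combination of derivatives $\partial_y\partial_x\bar k$ and $\partial_y\partial_y\bar k$. Convolve in $y$ with a function $\rho\in C_c^\infty(\R^3)$, and move the $y$-derivatives onto $\rho$. This gives
\[
|T_{0ijl}*\rho|\leq C_\rho(x^{\delta-2}+x^{\delta-1}).
\]
Together with \eqref{eq:T}, this shows that $T_{0ijl}*\rho$ is a bounded harmonic function on the half-space which vanishes on the boundary. So it is zero, and since $\rho$ is arbitrary, $T_{0ijl}=0$.

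The equation $\partial^aT_{ai0j}=0$ now reads $\partial_xT_{0i0j}=0$. Letting $x\to\infty$ in \eqref{eq:T} gives $T_{0i0j}=0$. A Weyl tensor in dimension four is determined by the components $T_{0i0j}$ and $T_{0ijl}$, so $T=0$.
\end{proof}

\subsection{The width of the collar}

\begin{proof}[Proof of Theorem \ref{C}]
For a filling of $\sigma\in\K$, let $\lambda>0$ be the largest number with
\[
\lambda\leq\lambda_0,\qquad\lambda\leq\ell,\qquad A(\lambda)\lambda^\delta\leq\eps_0 .
\]
At least one of the three inequalities is an equality. By Lemma \ref{lem:smooth}, it suffices to bound $\lambda$ from below. Suppose that $\lambda_i\to0$ along a sequence of fillings $(M_i,g_i)$ of $\sigma_i\in\K$, and put $A_i=A(\lambda_i)$.

We first show that $A_i\lambda_i^\delta\to0$. Otherwise, $A_i\lambda_i^\delta\geq c>0$ along a subsequence, and in particular $A_i\to\infty$. Choose $p_i=\Phi_i(x_i,\xi_i)$ with $x_i\leq\lambda_i$ and
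\[
\kappa_i:=|W|(p_i)=A_ix_i^\delta .
\]
Corollary \ref{cor:hyp} gives $\kappa_i\to0$, so $x_i/\lambda_i\to0$. Take $\sigma_i$-normal coordinates $y$ at $\xi_i$, and divide both $x$ and $y$ by $x_i$. In the new coordinates, $g_{\sigma_i}$ converges to the hyperbolic metric, and the domains of the charts $\Psi_i$ from Lemma \ref{lem:smooth} exhaust $\Hy^4$. The tensors $k_i=\kappa_i^{-1}(\Psi_i^*g_i-g_{\sigma_i})$ satisfy
\[
|\nabla^jk_i|\leq C_j\big(x^\delta+A_i^{-1}x_i^{3-\delta}x^3\big).
\]
A subsequence converges smoothly on compact sets to a tensor $k$ with $|\nabla^jk|\leq C_jx^\delta$.

On compact sets, the Weyl tensor of $g_{\sigma_i}$ is $O(x_i^3)=o(\kappa_i)$. Hence $\kappa_i^{-1}\Psi_i^*W_{g_i}$ converges to the linearized Weyl tensor $\dot W$ of $k$. The metrics $g_i$ are Einstein, so $\dive\dot W=0$. But $|\dot W|=1$ at the point $(1,0)$, which contradicts Lemma \ref{lem:liou}.

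It follows that $\lambda_i=\ell_i$ for large $i$. By Lemma \ref{lem:ode} there are no focal points at this height. So there is a geodesic $\gamma_i$ in $M_i$ with $r(\gamma_i(s))=|s|-\log\lambda_i$ for all $s\in\R$. By Corollary \ref{cor:hyp}, $(M_i,g_i,\gamma_i(0))$ converges to $\Hy^4$. Along a subsequence, $\gamma_i$ converges to a geodesic $\gamma$, and $r+\log\lambda_i$ converges to a $1$-Lipschitz function $r_\infty$ with $r_\infty(\gamma(s))=|s|$.

On $\{x\leq\lambda_i\}$, Lemma \ref{lem:ode} gives $|x^2U|\leq C(\lambda_i^2+A_i\lambda_i^\delta)\to0$. On the open set $\{r_\infty>0\}$ we therefore have
\[
|\nabla r_\infty|=1,\qquad\nabla^2r_\infty=g_{\Hy^4}-dr_\infty^2 .
\]
So on each component of this set, $r_\infty$ agrees with a Busemann function $\beta$. The component is open and closed in the connected set $\{\beta>0\}$, so it is the whole complement of a closed horoball. Any two such complements intersect, and hence there is only one component. Then $\beta(\gamma(s))=|s|$ for all $s$, which is impossible because $\beta$ is smooth.
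\end{proof}

\section{Compactness}\label{sec:cpt}

\subsection{Convergence of fillings}

\begin{defn}\label{def:conv}
Fillings $(M_i,g_i)$ of $\sigma_i$ \emph{converge} to a filling $(M,g)$ of $\sigma$ if $\sigma_i\to\sigma$ and the following holds. There are a chart $\Psi$ of $M$ and, for large $i$, diffeomorphisms $F_i:M\to M_i$ such that $F_i\circ\Psi$ is a chart of $M_i$, $F_i^*g_i\to g$ smoothly on compact sets, and
\[
(F_i\circ\Psi)^*g_i-g_{\sigma_i}\to\Psi^*g-g_\sigma\qquad\text{in }C^\infty_\mu .
\]
\end{defn}

\begin{lem}\label{lem:charts}
Let $\Psi,\Psi'$ be two charts on $(0,a)\times\Sigma$ of a filling of $\sigma\in\K$. Then $\Psi^{-1}\circ\Psi'=\exp Z$ on $(0,a')\times\Sigma$, for a vector field $Z$ with $|\nabla^jZ|\leq C_jx^\mu$. The constants $a'$ and $C_j$ depend only on $\K$, on $a$, and on bounds for $\Psi^*g-g_\sigma$ and $\Psi'^*g-g_\sigma$ in $C^\infty_\mu$.
\end{lem}

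\begin{proof}
The function $D=d(\Psi,\Psi')$ tends to zero as $x\to0$. We claim that $D\leq1$ on a collar of uniform width. If not, we consider a sequence of counterexamples and rescale coordinates about a point with $D=1$ and minimal $x$. In the limit we obtain two isometries of $\Hy^4$ whose distance is at most $1$ on $\{x\leq1\}$ and equals $1$ at some point. The first property forces them to agree on the boundary $\R^3$, so they are equal. This is a contradiction.

As maps from the metric $g_\sigma$ to the metric $g$, both charts have second fundamental form $O(x^\mu)$. Near their images, $g$ has negative curvature and large injectivity radius. The convexity of the distance function thus gives $\Delta D\leq Cx^\mu$ weakly. Since $0<\mu<3$, we have $\Delta x^\mu\geq cx^\mu$ for small $x$. The maximum principle gives $D\leq Cx^\mu$.

Therefore $\Psi^{-1}\circ\Psi'=\exp Z$ with $|Z|\leq Cx^\mu$. The transformation law of the Christoffel symbols gives $|\nabla^2Z|\leq C(|Z|+|\nabla Z|+x^\mu)$. Interpolation on unit balls and repeated differentiation give the remaining bounds.
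\end{proof}

This lemma has two consequences. First, if Definition \ref{def:conv} holds for one chart $\Psi$ of the limit, then it holds for every chart, with the same maps $F_i$. Second, limits are unique up to isomorphism. Indeed, given two limits with maps $F_i$ and $F_i'$, apply the lemma to the charts $F_i\circ\Psi$ and $F_i'\circ\Psi'$. A subsequence of $(F_i')^{-1}\circ F_i$ then converges to an isometry $f$ with $d(f\circ\Psi,\Psi')\leq Cx^\mu$, and Lemma \ref{lem:iso} applies.

\subsection{The interior}

The first lemma is a quantitative form of the focusing argument in \cite{WY99,CaG99}.

\begin{lem}\label{lem:depth}
Under the assumptions of Theorem \ref{D}, the functions $x$ on $M_i$ are uniformly bounded from above. For each $a>0$, the sets $\{x\geq a\}\subset M_i$ have uniformly bounded diameter.
\end{lem}

\begin{proof}
By Theorem \ref{C} and Lemma \ref{lem:ode}, the level sets $\{x=a\}$ have bounded diameter for each small $a$. So the second statement follows from the first. In proving the first, we may multiply all $\sigma_i$ by a fixed conformal factor.

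Every point lies on a normal geodesic which has no focal point before it. By \eqref{eq:ric}, it suffices to find $a_1\geq0$ and $c>0$ such that $\tr U\geq c$ on $\{x=a_1\}$ for all large $i$. For then $\tr U$ blows up before $x^2$ exceeds $a_1^2+6/c$.

If the Yamabe constant is positive, we arrange that $\scal_\sigma>0$ and take $a_1=0$. Otherwise, we arrange that $\scal_\sigma=0$. Since $\sigma$ is not flat, $P\neq0$ on some closed ball $B\subset\Sigma$. Choose $w$ with $\Delta w=1$ outside $B$, and consider the metrics $e^{2\tau w}\sigma_i$ with $0\leq\tau\leq1$. They lie in a compact set, so Theorem \ref{C} and Lemma \ref{lem:ode} give $|U-P|\leq Cx^{\delta-2}$ on a uniform collar. By \eqref{eq:ric}, there are $a_1,c_1>0$ such that, for all small $\tau$ and large $i$,
\[
\tr U(a_1)\geq\tr P+c_1\quad\text{on }B,\qquad\tr U(a_1)\geq\tr P\quad\text{on }\Sigma .
\]
For the metric $e^{2\tau w}\sigma$ we have $\tr P=e^{-2\tau w}(\tau\Delta w-\frac12\tau^2|dw|^2)$. This is $O(\tau)$ everywhere, and it is positive outside $B$ if $\tau>0$ is small. We fix such a $\tau$ and obtain the required bound for large $i$.
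\end{proof}

The next lemma is essentially known, compare \cite{And08,CGQ20}. We include a short proof.

\begin{lem}\label{lem:ale}
The compact core $Y$ of a nonflat Ricci-flat ALE four-manifold does not embed smoothly in a homology four-sphere.
\end{lem}

\begin{proof}
By the splitting theorem and Bishop's inequality, $\partial Y=S^3/\Gamma$ with $\Gamma\neq1$. Suppose that $Y$ embeds, and let $Y'$ be the closure of its complement. The Mayer--Vietoris sequence and Alexander duality give
\[
H_2(Y)=H_3(Y)=0,\qquad\Gamma^{\rm ab}\cong H_1(Y)\oplus H_1(Y'),\qquad H_1(Y')\cong H_1(Y).
\]
Hence $\chi(Y)=1$, and the signature $\tau(Y)$ vanishes.

In the list of spherical space form groups \cite{Mil57}, the abelianization is cyclic except for the groups $Q_{8j}\times\Z_m$ with $m$ odd, where it is $\Z_2^2\times\Z_m$. Since $\Gamma^{\rm ab}$ is a direct double, $\Gamma$ is the binary icosahedral group or a quaternion group $Q_{8j}$. Up to orientation, $S^3/\Gamma$ is therefore the link of a singularity of type $E_8$ or $D_{2j+2}$. Let $s\geq4$ be the rank of this root system.

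The Gauss--Bonnet and signature formulas imply that every oriented Ricci-flat ALE four-manifold with link $S^3/\Gamma$ satisfies
\[
3|\tau+\eta|\leq2(\chi-|\Gamma|^{-1}),
\]
where $\eta$ is the eta invariant of the link \cite{Nak90}. For $Y$, this gives $3|\eta|<2$. For Kronheimer's ALE space \cite{Kro89}, we have $\chi=s+1$ and $|\tau|=s$, which gives $3|\eta|\geq s-2+2|\Gamma|^{-1}>2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\Psi_i$ be the charts on $(0,a)\times\Sigma$ from Theorem \ref{C}, with $\delta=5/2$. By Lemma \ref{lem:depth}, every point of $M_i$ lies within bounded distance of the collar. The Bishop--Gromov inequality then gives $\vol B(p,s)\geq cs^4$ for all $p$ and all $s\leq1$. By \cite[Theorem 1.13]{CN15}, the $L^2$-norm of the curvature on unit balls is uniformly bounded. The core $\{x\geq a/2\}$ is covered by a bounded number of unit balls, and $x^\delta$ is square integrable on the collar. So $\int|W|^2$ is bounded. The Gauss--Bonnet formula for the region bounded by $\Psi_i(\{a/2\}\times\Sigma)$ then bounds $\chi(M_i)$.

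Now assume that the $M_i$ embed in homology spheres. Suppose that their curvatures are unbounded, and rescale at points of maximal curvature. In the limit we obtain a complete nonflat Ricci-flat manifold with Euclidean volume growth and square integrable curvature. By \cite{BKN89}, it is ALE. Its compact core embeds in $M_i$ for large $i$, which contradicts Lemma \ref{lem:ale}.

So the $M_i$ have uniformly bounded geometry. Take base points in the cores. A subsequence converges smoothly to a complete Einstein manifold $(M,g)$, by means of embeddings $f_i$ of an exhaustion of $M$. Passing to a further subsequence, $f_i^{-1}\circ\Psi_i$ converges smoothly on compact sets to an embedding $\Psi$ with $\Psi^*g-g_\sigma\in C^\infty_\delta$. Its image is a neighborhood of infinity, by Lemma \ref{lem:depth}. Hence $(M,g)$ is a filling of $\sigma$, and $\Psi$ is a chart.

On $\Psi([a/4,a/2]\times\Sigma)$, the maps $f_i^{-1}\circ\Psi_i\circ\Psi^{-1}$ converge to the identity. Interpolating there, we obtain diffeomorphisms $F_i:M\to M_i$ which agree with $f_i$ on the inside and with $\Psi_i\circ\Psi^{-1}$ on the outside. The tensors $\Psi_i^*g_i-g_{\sigma_i}$ converge locally and are bounded in $C^\infty_\delta$. Since $\delta>\mu$, they converge in $C^\infty_\mu$.
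\end{proof}

\section{Existence of fillings}\label{sec:ex}

\subsection{The local structure of the moduli space}

Let $G$ be a finite group acting on a closed connected three-manifold $\Sigma$. Let $\sigma_t$ be a path of $G$-invariant metrics which is polynomial in $t$, where $t$ ranges over an open interval $I$. Let $\M$ be the set of pairs $(t,[M,g])$, where $[M,g]$ is an isomorphism class of fillings of $\sigma_t$.

The group $G$ acts on $\M$ by precomposing normal collars. The fixed points are the fillings to which $G$ extends by isometries. We call a fixed point \emph{regular} if every $G$-invariant solution $k\in C^\infty_\mu$ of the linearized Einstein equation has the form $\Lie_Zg$ with $Z\in C^\infty_\mu$.

Fix a point $(t_*,[M,g_*])\in\M$, and identify the end of $M$ with $(0,a)\times\Sigma$ by the normal collar. Let $\zeta(x)$ be a cutoff function which equals $1$ near $x=0$ and has small support. For $t$ near $t_*$, put
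\[
\hg_t=g_*+\zeta(x)(g_{\sigma_t}-g_{\sigma_{t_*}}).
\]
Then $\ric_{\hg_t}+3\hg_t$ lies in $C^\infty_3$ and depends analytically on $t$. Write $B_g(h)=-\dive_gh+\frac12d\tr_gh$, and recall that $B_g(\Lie_Zg)=\nabla^*\nabla Z-\ric_g(Z)$. As in \cite{Biq00,Lee06}, we consider the gauged Einstein operator
\[
\F(t,h)=\ric_g+3g+\tfrac12\Lie_{\omega^\sharp}g,\qquad g=\hg_t+h,\quad\omega=B_{\hg_t}(h).
\]
It is a real analytic map from a neighborhood of $(t_*,0)$ in $\R\times C^{4,\alpha}_\mu$ to $C^{2,\alpha}_\mu$. We have $2D_h\F(t_*,0)=\Delta_E$, where $\Delta_E=\Delta_L+6$ is the Einstein operator.

We use two facts from \cite[Theorem C, Propositions D and E]{Lee06}. For $s\geq0$, the operator $\Delta_E+s$ is Fredholm of index zero on the spaces of weight $\mu$, and its kernel is the $L^2$-kernel. The operator $\nabla^*\nabla+3$ on vector fields is an isomorphism on the spaces of any weight in $(-1,4)$. If $g_*$ is $G$-invariant, then $\Delta_E$ also has index zero on invariant tensors, because $\Delta_E+s$ is invertible for large $s$.

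\begin{prop}\label{prop:local}
Let $\mathcal Z$ be the zero set of $\F$ in a sufficiently small neighborhood of $(t_*,0)$. Then the following holds.
\begin{itemize}
\item[(i)] For $(t,h)\in\mathcal Z$, the metric $\hg_t+h$ is a filling of $\sigma_t$. This defines an injective map $\phi:\mathcal Z\to\M$.
\item[(ii)] A sequence in $\M$ converges to $\phi(t,h)$ if and only if it is eventually of the form $\phi(t_i,h_i)$ with $(t_i,h_i)\to(t,h)$.
\item[(iii)] Suppose that $\phi(t_*,0)$ is fixed by $G$. Then $\phi(t,h)$ is fixed if and only if $h$ is invariant. Such a point is regular if and only if $D_h\F(t,h)$ is invertible on invariant tensors.
\end{itemize}
\end{prop}

\begin{proof}
By elliptic regularity, the zeros lie in $C^\infty_\mu$, and the topologies of $C^{4,\alpha}_\mu$ and $C^\infty_\mu$ agree on $\mathcal Z$. Applying $B_g$ to the equation $\F=0$ gives $\nabla^*\nabla\omega-\ric_g(\omega)=0$. Since $\ric_g<0$ and $\omega$ decays, the maximum principle gives $\omega=0$. So $g$ is Einstein. By Section \ref{sec:not}, it is a filling, and the coordinate collar is a chart.

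Next we fix the gauge. For arbitrary $(t,h)$ near $(t_*,0)$ and $g=\hg_t+h$, put
\[
\mathcal G(Z)=B_{\hg_t}\big((\exp Z)^*g-\hg_t\big),
\]
where $\exp$ refers to $g_*$. For $\nu\in\{0,\mu\}$, this is a $C^1$ map from a ball in $C^{2,\alpha}_\nu$ to $C^{0,\alpha}_\nu$. Its derivative is close to the isomorphism $\nabla^*\nabla+3$. By the inverse function theorem, $\mathcal G$ is injective on a ball of fixed radius. It has a zero $Z$ in this ball with
\begin{equation}\label{eq:gauge}
\|Z\|_{C^{2,\alpha}_\mu}\leq C\|B_{\hg_t}(h)\|_{C^{0,\alpha}_\mu}.
\end{equation}

Suppose that $\phi$ is not injective on any neighborhood of $(t_*,0)$. Then there are zeros $(t_i,h_i)\neq(t_i,h_i')$ tending to $(t_*,0)$, and isomorphisms $f_i$ with $f_i^*(\hg_{t_i}+h_i')=\hg_{t_i}+h_i$. By Lemma \ref{lem:charts}, the $f_i$ are given near infinity by vector fields which are uniformly bounded in $C^\infty_\mu$. A subsequence therefore converges to an isometry of $g_*$. By Lemma \ref{lem:iso}, this isometry is the identity near infinity, and hence everywhere. So $f_i=\exp Z_i$ with $Z_i\to0$ in $C^{2,\alpha}_0$. Both $Z_i$ and $0$ are zeros of the map $\mathcal G$ for $\hg_{t_i}+h_i'$. Thus $Z_i=0$ and $h_i=h_i'$ for large $i$. This contradiction proves (i).

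For (ii), one implication is immediate. For the other, we use the coordinate collar as the chart in Definition \ref{def:conv}. The sequence is then represented by Einstein metrics $\hg_{t_i}+h_i'$ with $h_i'\to h$ in $C^\infty_\mu$. Since $B_{\hg_t}(h)=0$, the zeros $Z_i$ in \eqref{eq:gauge} tend to zero. By elliptic regularity, they do so in $C^\infty_\mu$. Pulling back by $\exp Z_i$ gives zeros $(t_i,h_i)$ of $\F$ which converge to $(t,h)$.

The first statement in (iii) follows from the equivariance and injectivity of $\phi$. For the second, suppose that $D_h\F(t,h)k=0$. Applying $B_g$ gives $(\nabla^*\nabla+3)B_{\hg_t}(k)=0$. So the kernel of $D_h\F(t,h)$ consists of the solutions of the linearized Einstein equation with $B_{\hg_t}(k)=0$. The operator $Z\mapsto B_{\hg_t}(\Lie_Zg)$ is an isomorphism, so every solution can be brought into this gauge by subtracting a unique Lie derivative. Hence the point is regular exactly when $D_h\F(t,h)$ is injective on invariant tensors. Since the index is zero, this proves (iii).
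\end{proof}

The maps $\phi$ thus define a first countable topology on $\M$, whose convergent sequences are those of Definition \ref{def:conv}. It is Hausdorff, because limits are unique.

Let $X$ be a compact four-manifold with boundary $\Sigma$, to which the action of $G$ extends. Let $\M_X$ be the set of those fixed points whose compactification is equivariantly $C^1$-diffeomorphic to $X$ relative to $\Sigma$. By Proposition \ref{prop:local}, $\M_X$ is open and closed in the fixed point set, and hence closed in $\M$.

\subsection{Analytic continuation}

\begin{prop}\label{prop:parity}
Assume that $X$ embeds in $S^4$, that $[0,1]\subset I$, and that all $\sigma_t$ have positive Yamabe type. Suppose that $\M_X$ has exactly one point over $t=0$ and that this point is regular. Then $\M_X$ has a point over $t=1$.
\end{prop}

\begin{proof}
By Theorem \ref{D}, the part of $\M_X$ over any compact subinterval of $I$ is sequentially compact. Let $\mathcal R\subset\M_X$ be the set of regular points, and let $N(t)$ be the number of points of $\mathcal R$ over $t$.

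Fix $z\in\M_X$ over $t_0$. We apply Lyapunov--Schmidt reduction to $\F$ on invariant tensors. By Proposition \ref{prop:local}, a neighborhood of $z$ is identified with the zero set of a real analytic map $f(t,v)$ from a neighborhood of $(t_0,0)$ in $\R\times\R^d$ to $\R^d$. Here $\mathcal R$ corresponds to the set where $f=0$ and $\det D_vf\neq0$.

Consider those irreducible components of the complex zero germ of $f$ on which $\det D_vf$ does not vanish identically. By the implicit function theorem, each of them is a curve on which $t$ is nonconstant. On such a curve, the determinant can vanish only at $z$. Near $z$, the set $\mathcal R\setminus\{z\}$ therefore consists of the real points of these curves other than $z$.

A curve which is not invariant under complex conjugation has no such points. For an invariant curve, conjugation lifts to an antiholomorphic involution of the normalization, whose fixed set is an arc through the origin. This gives two half-branches. So near $z$, the set $\mathcal R\setminus\{z\}$ is an even number of disjoint arcs tending to $z$. Each arc is a graph over an interval $(t_0,t_0+\eps)$ or $(t_0-\eps,t_0)$.

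In particular, the closure of $\mathcal R$ meets the fiber over $t_0$ in a discrete set, which is finite by compactness. Again by compactness, all regular points over $t$ lie on the arcs issuing from this finite set, provided that $t\neq t_0$ is close to $t_0$. Hence $N$ is finite and constant on $(t_0-\eps,t_0)$ and on $(t_0,t_0+\eps)$ for small $\eps$, and the two values have the same parity.

Near $t=0$ we have $N=1$. So $N(t)$ is odd for all but finitely many $t\in[0,1]$. By compactness, the fiber over $t=1$ is not empty.
\end{proof}

\subsection{The hyperbolic starting point}

\begin{lem}\label{lem:unique}
Let $\sigma$ be a metric of nonnegative Yamabe type on $\Sigma$. Assume that the universal cover $\Omega$ of $\Sigma$ is conformal to an open subset of $S^3$. Then, up to isomorphism, $\sigma$ has at most one filling for which $\pi_1(\Sigma)\to\pi_1(M)$ is bijective. Such a filling is hyperbolic.
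\end{lem}

\begin{proof}
We may assume that $\scal_\sigma\geq0$. The universal cover $\widetilde M$ has boundary $\Omega$. Proposition \ref{prop:sub} and Lemma \ref{lem:sob} give $\theta(p)\geq1$ for $p\in\widetilde M$, so $\widetilde M=\Hy^4$. By \eqref{eq:jac}, we then have $\Phi^*g=g_\sigma$.

Given two such fillings, $\Phi'\circ\Phi^{-1}$ is therefore an isometry of their collars. The preimages of the collars in $\Hy^4$ are connected. So a lift of this isometry extends to an isometry of $\Hy^4$, which intertwines the two actions of $\pi_1(\Sigma)$. It descends to an isomorphism of the fillings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Klein combination, the interior of $X_\Sigma$ has a convex cocompact hyperbolic structure $\Hy^4/\Gamma$. Here $\Gamma$ is the free product of conjugates of the groups $\Gamma_j$ and of $l$ loxodromic cyclic groups. If the factors are placed far apart, the limit set has dimension less than $1/2$. The conformal boundary then contains a metric $\sigma_0$ of positive scalar curvature \cite{SY88,Nay97}.

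Choose a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index, and put $G=\Gamma/\Gamma'$. Let $X$ be the compactification of $\Hy^4/\Gamma'$, so that $X/G=X_\Sigma$. The manifold $X$ is orientable and is built from balls and one-handles. Hence it embeds in $S^4$, and $\pi_1(\partial X)\to\pi_1(X)$ is bijective. The universal cover of $\partial X$ is thus the domain of discontinuity of $\Gamma$.

Assume first that $[\sigma]$ has positive Yamabe type. Marques proved that the space of metrics of positive scalar curvature on $\Sigma$, modulo diffeomorphisms, is path connected \cite{Mar12}. After pulling back $\sigma$ by a diffeomorphism, we can therefore join $\sigma_0$ to $\sigma$ by a continuous path of metrics of positive Yamabe type. This condition is $C^2$-open. Approximating by Bernstein polynomials, we may take the path to be polynomial and defined on an open interval containing $[0,1]$. We lift it to a $G$-invariant path on $\partial X$, which again has positive Yamabe type.

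By Lemma \ref{lem:unique}, the hyperbolic metric is the only point of $\M_X$ over $t=0$. On a hyperbolic manifold, $\Delta_E$ has no $L^2$-kernel \cite{Lee06}, so this point is regular. Proposition \ref{prop:parity} now gives a $G$-invariant PE metric on the interior of $X$ whose conformal boundary is the lift of $[\sigma]$. Its quotient by $G$ is the required metric.

Finally, assume that the Yamabe constant is zero, and take $\sigma$ to be scalar-flat. Since $\ric_\sigma\not\equiv0$, the first eigenvalue of the conformal Laplacian of $\sigma-\tau\ric_\sigma$ has positive derivative at $\tau=0$. For small $\tau>0$, these metrics have positive Yamabe type, and they all lie in one path component of such metrics. So after one diffeomorphism, the previous argument gives a point of $\M_X$ over each of them. The lift of $[\sigma]$ has Yamabe constant zero and contains no flat metric, because its scalar-flat representative is unique up to scale. Theorem \ref{D} therefore gives a limit as $\tau\to0$. This limit lies in the closed set $\M_X$ for the path $\tau\mapsto\sigma-\tau\ric_\sigma$.
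\end{proof}

\section{The volume-renormalized mass of fillings}\label{sec:mass}

Let $g$ and $\hg$ be fillings of $\sigma$. We identify their ends by the normal collars and put $h=g-\hg$. The volume-renormalized mass of \cite{DKM} is
\begin{align*}
\m_{{\rm VR},\hg}(g)=\lim_{R\to\infty}\Big(&\int_{\Sigma_R}(\dive_{\hg}h-d\tr_{\hg}h)(\nu)\,dA\\
&+6\big(\vol_g\{r<R\}-\vol_{\hg}\{r<R\}\big)\Big).
\end{align*}
We use two facts from \cite[Section 3.1]{DKM}. The mass is additive under a change of the reference metric. On PE metrics, it is the negative of the renormalized Einstein--Hilbert action, which is an analytic functional on $\hg+C^{4,\alpha}_\mu$ whose critical points are the PE metrics. In particular, the mass is constant along differentiable paths of PE metrics in this space.

\begin{proof}[Proof of Theorem \ref{E}]
On the uniform collar $\{x<a\}$ of Theorem \ref{C}, the tensor $U$ is uniformly bounded. By \eqref{eq:ric}, $\tr U=\tr P+O(x^2)$. Since $(\log\det\J)'=-x\tr U$, we obtain
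\[
dV_g=x^{-4}\big(1-\tfrac12x^2\tr P+O(x^4)\big)\,dx\,dV_\sigma ,
\]
with an error term which is uniform in $g$. The same formula holds for $\hg$.

The tensor $h$ is tangential and lies in $C^\infty_3$, so these formulas imply $\tr_{\hg}h=O(x^4)$. As $\sigma_x$ is smooth up to the boundary, the integrand on $\Sigma_R$ is $O(x^4)$, and the surface integral tends to zero. The difference of the volumes of the collars is uniformly bounded. Hence
\[
\big|\m_{{\rm VR},\hg}(g)-6\vol_g\{x\geq a\}\big|\leq C,
\]
where $C$ depends only on $\sigma$ and $\hg$. This gives the lower bound. The upper bound follows from Lemma \ref{lem:depth} and Bishop's inequality.

For the last statement, we apply Section \ref{sec:ex} to the constant path $\sigma_t=\sigma$ and the trivial group. By Theorem \ref{D}, the fillings which embed in homology spheres form a sequentially compact set. It therefore suffices to show that the mass is locally constant on $\M$.

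By Lyapunov--Schmidt reduction, $\mathcal Z$ is a finite-dimensional real analytic set. Every point near $(t_*,0)$ is joined to it by a piecewise analytic path in $\mathcal Z$. So the mass of $g=g_*+h$ with respect to $g_*$ vanishes when it is computed in the coordinate collar.

By Lemma \ref{lem:charts}, the normal collar of $g$ differs from the coordinate collar by $\exp Z$ with $Z\in C^\infty_\mu$. After cutting off $Z$ close to infinity, the metrics $(\exp sZ)^*g$, $0\leq s\leq1$, form a differentiable path of PE metrics in $g_*+C^{4,\alpha}_\mu$. So the mass also vanishes when it is computed in the normal collar. Additivity gives $\m_{{\rm VR},\hg}(g)=\m_{{\rm VR},\hg}(g_*)$.
\end{proof}

\end{document}
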